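# A polynomial Subspace Theorem and the number of zeros of a linear recurrence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a non-degenerate linear recurrence sequence of order $d$ in characteristic zero has at most $\exp(O(d^2))$ zeros, and at most $d^{O(d)}$ zeros if it is simple or integer-valued. The best previous general bound was doubly exponential. The main tool is a new proof of the parametric Subspace Theorem in which the number of exceptional subspaces is polynomial in the dimension. This answers a question of Evertse. We also bound the number of non-degenerate solutions of a linear equation in $n$ unknowns from a multiplicative group of rank $r$ by $n^{O(n(r+1))}$. For fixed $r$ this is optimal up to the constant in the exponent. All results are unconditional.

## 1. Introduction

Throughout, $C$ and $c$ denote positive absolute constants, which may change from line to line.

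A linear recurrence sequence (LRS) of order $d$ over a field of characteristic zero has the form
$$u_n=\sum_{i=1}^s P_i(n)\lambda_i^n\qquad(n\in\mathbb Z).$$
Here the roots $\lambda_i$ are distinct and non-zero, the $P_i$ are non-zero polynomials, and $d=\sum(1+\deg P_i)$. The sequence is *simple* if all $P_i$ are constant. It is *non-degenerate* if no $\lambda_i/\lambda_j$ with $i\ne j$ is a root of unity.

By the Skolem–Mahler–Lech theorem, a non-degenerate LRS has finitely many zeros. This leaves two questions: where the zeros are, and how many there can be.

The first is the Skolem Problem. It is decidable up to order four [MST, V], and more generally under various conjectures [BLN, LOW]. Bacik, Ouaknine, Purser and Worrell [BOPW] compute all $p$-adic zeros assuming the $p$-adic Schanuel Conjecture, but cannot in general tell which of them are integers. **We do not decide the Skolem Problem.** We address the second question, with bounds that involve no prime, no conjecture, and no dependence on the size of the coefficients.

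**Theorem 1.** *The number of integer zeros of a non-degenerate LRS of order $d\ge2$ in characteristic zero is at most*

* *(a) $d^{Cd}$, if the sequence is simple;*
* *(b) $d^{Cd}\log(2D)$, if every root is algebraic of degree at most $D$; in particular $d^{Cd}$ for integer or rational sequences;*
* *(c) $\exp(Cd^2)$ in all cases.*

**Theorem 2.** *Let $n\ge2$, let $F$ be a field of characteristic zero, let $\Gamma\subset(F^*)^n$ be a group of rank $r$, and let $a_1,\dots,a_n\in F^*$. The equation $a_1x_1+\dots+a_nx_n=1$ has at most $n^{Cn(r+1)}$ solutions $x\in\Gamma$ for which no non-empty subsum of the left side vanishes.*

The dependence on $n$ is optimal up to the constant. For a prime $p$, the equation $-x_1-\dots-x_{p-1}=1$ has at least $(p-1)!$ such solutions in roots of unity. Splitting one term into equal parts extends this example to any $n\ge p-1$.

The best previous bounds were as follows.

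| Quantity | Previous bound | This paper |
|---|---|---|
| Zeros of an arbitrary LRS | $\exp\exp(70d)$ [AV2], improving Schmidt's triple exponential [S2] | $\exp(Cd^2)$ |
| Zeros of a simple LRS | $\exp(Cd^5\log d)$ [AV1] | $\exp(Cd\log d)$ |
| Zeros of an integer LRS | $\exp(Cd^3\log d)$, from [SS] | $\exp(Cd\log d)$ |
| Solutions in Theorem 2 | $(8n)^{4n^4(n+r+1)}$ [AV1], improving [ESS] | $n^{Cn(r+1)}$ |

Both theorems rest on a new quantitative Subspace Theorem. For a function $f$ on the places of a number field $K$, write
$$\int f=\sum_v\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}f(v).$$
This is unchanged when $f$ is pulled back to a larger field. The absolute values $|\cdot|_v$ extend the usual ones on $\mathbb Q$, so the product formula reads $\int\log|y|_v=0$.

Let $n\ge2$. Let $\mathcal L$ be a set of $R$ linear forms in $n$ variables, whose coefficients lie in $K$ and have logarithmic Weil height at most $H$. For each $v$, choose linearly independent $\ell_{1v},\dots,\ell_{nv}\in\mathcal L$. Choose also real numbers $c_{iv}$, almost all zero, with
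$$\sum_i c_{iv}=0\quad\text{for all }v,\qquad \int\max_i|c_{iv}|\le1 .$$
For non-zero $x\in\overline{\mathbb Q}^n$ and $t\ge0$ put
$$h_t(x)=\int\max_i\bigl(\log|\ell_{iv}(x)|_v-tc_{iv}\bigr),\qquad \Delta=\int\log|\det(\ell_{1v},\dots,\ell_{nv})|_v .$$

**Theorem 3.** *Let $0<\delta\le1$ and $t_0=\max(H,3\delta^{-1}\log n)$. There are at most $(n\delta^{-1}\log 2R)^C$ proper subspaces of $\overline{\mathbb Q}^n$ such that, for every $t\ge t_0$, one of them contains all solutions of*
$$h_t(x)\le \Delta/n-\delta t. \tag{1}$$

With a slightly different normalisation and threshold, Evertse and Ferretti [EF] obtained the bound $10^6\,2^{2n}n^{10}\delta^{-3}\log(3R/\delta)\log(\delta^{-1}\log3R)$. This is better than ours in $\delta$ and $R$, but exponential in $n$. Evertse [E2, §2] raised the possibility of a polynomial dependence on $n$, adding that "probably this would require a new method of proof for the Subspace Theorem".

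**Method.** The auxiliary polynomials and the gap principle come from Schmidt [S1]. The use of the Product Theorem together with the law of large numbers comes from Faltings and Wüstholz [FW]. We avoid both Schmidt's passage to exterior powers and the induction on subvarieties in [FW].

Instead we apply the Product Theorem on a space of *bases*, to a positive proportion of all polynomials at once. It produces a second flag beside each flag of successive minima, and too few polynomials are adapted to both.

The division into large and small solutions follows [ESS]. For small solutions we use a second-moment argument over Galois conjugates. The idea of removing polynomial coefficients by conjugation goes back to Schlickewei and Schmidt (see [S2]).

## 2. Tools

For a non-zero vector $x$ put $h(x)=\int\max_i\log|x_i|_v$. The height of a polynomial, matrix or subspace is that of its coefficient vector or Plücker vector. The zero subspace has height $0$. For a number $y\ne0$, $h(y)$ is the height of $(1,y)$, so $\int\bigl|\log|y|_v\bigr|=2h(y)$.

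We use Bézout's inequality, Northcott's theorem, Hoeffding's inequality, and the following results.

**(A) Absolute Minkowski theorem** ([RT]; [EF, Prop. 9.2]). For every $t\geq 0$ there is a basis $x_1,\dots,x_n$ of $\overline{\mathbb Q}^n$ with $\sum h_t(x_j)\le\Delta+n^2$.

**(B) Siegel's lemma** [BV]. A subspace $U\subset K^N$ has a basis whose heights sum to at most $h(U)+O_K(N)$. Also, by finiteness of the class number and the unit theorem, every non-zero $x\in K^N$ has a non-zero multiple in $\mathcal O_K^N$ whose entries have all conjugates $O_K(e^{h(x)})$.

**(C) Product Theorem** (Faltings; in this form [E1, Thms. 1 and 2]). Let $m\ge2$, $l\ge1$ and $M=ml$. There is $\Omega=(2M)^{CM}$ with the following property.

Let $F\ne0$ be a multihomogeneous polynomial over $K$ on $(\mathbb P^l)^m$, of multidegree $(r_1,\dots,r_m)$ with $r_k/r_{k+1}\ge\Omega$. A derivative of order $e_k$ in the $k$-th block has *weighted order* $\sum e_k/r_k$. Let $V_\sigma$ be the locus where all derivatives of $F$ of weighted order at most $\sigma$ vanish. Then every common irreducible component of $V_\sigma$ and $V_{\sigma+1/(M+1)}$ is a product $Y_1\times\dots\times Y_m$. Each $Y_k$ has degree at most $\Omega$, is defined over an extension of $K$ of degree at most $\Omega$, and satisfies
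$$r_k\,\hat h(Y_k)/\deg Y_k\le\Omega\,(r_1+\dots+r_m+h(F)).$$
Here $\hat h$ is Faltings' height of a projective variety.

**(D) Zhang's inequality** [Z, Thm. 5.2]. In an irreducible $Y\subset\mathbb P^l$, the algebraic points of height at most $\hat h(Y)/\deg Y+1$ are Zariski dense.

**(E) Numbers of small height.** Let $y\ne0$ be algebraic of degree $D$. If $y$ is not a root of unity, then $h(y)\ge c/D^2$ [D]. By Mignotte's angular equidistribution theorem [M], the mean of $y'/|y'|$ over the conjugates $y'$ of $y$ has modulus at most $C\bigl(h(y)+D^{-1}\log 2D\bigr)^{1/3}$.

**(F) Forster's theorem** [F]. Let $v_1,\dots,v_J\in\mathbb R^N$ with $J\ge N$, and suppose any $N$ of them are independent. Then there is $A\in GL_N(\mathbb R)$ such that the unit vectors $\varphi_j=Av_j/|Av_j|$ satisfy $J^{-1}\sum_j\varphi_j\varphi_j^{\mathsf T}=I/N$.

We need (C) for many polynomials simultaneously.

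**Lemma 4.** *Fix $K$, a point $g\in(\mathbb P^l)^m(\overline{\mathbb Q})$, a real $B\ge1$, and positive reals $t_1,\dots,t_m$ with $t_{k+1}\ge2\Omega t_k$. Let $T$ be sufficiently large and put $r_k=\lfloor T/t_k\rfloor$. Let $\mathcal F$ be a set of at most $e^{r_1}$ polynomials of multidegree $(r_k)$ such that*

* *their coefficients lie in $\mathcal O_K$ and have all conjugates at most $e^{Br_1}$ in modulus;*
* *their derivatives of weighted order at most $1$ vanish at $g$.*

*Then all members of $\mathcal F$ vanish on a product $Y_1\times\dots\times Y_m\ni g$ of irreducible varieties, such that the points of height at most $7\Omega Bt_k/t_1$ are dense in $Y_k$.*

*Proof.* If $\mathcal F$ has no non-zero member, take $Y_k=\mathbb P^l$. Otherwise let $\mathcal S$ be the set of products of irreducible varieties that contain $g$, obey the degree and field bounds in (C), and have $\hat h(Y_k)/\deg Y_k\le6\Omega Bt_k/t_1$. By Northcott's theorem for Chow forms, $\mathcal S$ is finite. It does not depend on $T$.

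Let $F\ne0$ be a linear combination of $\mathcal F$ with coefficients in $\{0,\dots,|\mathcal S|+1\}$. For large $T$ we have $h(F)\le3Br_1$ and $\sum r_k\le2r_1$. Choose nested irreducible components through $g$ of the $M+1$ sets $V_{j/(M+1)}$, $1\le j\le M+1$. Their dimensions lie in $[0,M-1]$, so two consecutive ones coincide. By (C), $F$ vanishes on a member of $\mathcal S$.

The coefficient vectors of the combinations vanishing on a given member of $\mathcal S$ form a linear subspace. A grid with more than $|\mathcal S|$ values in each coordinate cannot be covered by $|\mathcal S|$ proper subspaces. Hence all of $\mathcal F$ vanishes on one member of $\mathcal S$. Now apply (D). ∎

## 3. Proof of Theorem 3

Put $\Lambda=n\delta^{-1}\log2R$ and
$$\gamma=\frac{\delta}{4n},\qquad \varepsilon=\frac{\gamma}{8n^2},\qquad \eta=\frac{\gamma}{20R^n},\qquad m=\bigl\lceil2\varepsilon^{-2}\log(8nR^n)\bigr\rceil .$$
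Let $\Omega$ be as in (C) with $l=n^2-1$. Both $m$ and $\log\Omega$ are at most $\Lambda^C$.

The letter $E$ denotes a quantity $\exp(\Lambda^C)t_0$, where $C$ may increase from line to line. We let $t_*$ be a quantity of the same form, large enough compared with all the $E$'s below. None of them depends on $t_*$.

### 3.1. Elementary estimates

Consider the coefficient matrices of all bases contained in $\mathcal L$, together with their inverses. Let $A_v$ be the maximum of $1$ and the $v$-adic absolute values of their entries. There are at most $R^n$ bases, so $\int\log A_v\le E$. Hence $|\Delta|\le E$ and $h_0(x)\ge-E$. Also $|h_t(x)-h_{t'}(x)|\le|t-t'|$.

For a subspace $U$ with basis $z_1,\dots,z_e$ and a set $I\subset\{1,\dots,n\}$ of size $e$, put $p_{Iv}=\det(\ell_{iv}(z_j))_{i\in I,\,j\le e}$ and $c_{Iv}=\sum_{i\in I}c_{iv}$. Define
$$h_t(U)=\int\max_I(\log|p_{Iv}|_v-tc_{Iv}),\qquad w(U)=\int\max_{I:\,p_{Iv}\ne0}(-c_{Iv}).$$
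Both are $0$ for $U=0$, and always $|w(U)|\le n$.

Scale the basis so that one Plücker coordinate equals $1$. Up to sign, the $p_{Iv}$ take at most $R^n$ non-zero values. By the Cauchy–Binet formula each has height at most $h(U)+E$. Therefore
$$|h_t(U)-t\,w(U)|\le2R^nh(U)+E. \tag{2}$$

Expanding determinants and using $\sum_ic_{iv}=0$, we get, whenever $U\oplus\langle x_j:j\in J\rangle=\overline{\mathbb Q}^n$ with the $x_j$ independent,
$$h_t(\langle x_j:j\in J\rangle)\le\sum_{j\in J}h_t(x_j)+\log n!,\qquad \Delta\le h_t(U)+\sum_{j\in J}h_t(x_j)+\log n!. \tag{3}$$

**Gap principle.** *For $\tau\ge t_0$, all solutions of (1) with $\tau\le t\le(1+\delta/2)\tau$ lie in one proper subspace.*

Indeed, these solutions satisfy $h_\tau(x)\le\Delta/n-\delta\tau/2<\Delta/n-\log n$. If $n$ of them were independent, they would contradict (3) with $U=0$.

### 3.2. Tame and wild parameters

For each $t\ge t_*$ fix a basis $x_1,\dots,x_n$ as in (A), and put $\mu_j=h_t(x_j)/t$. The estimates above give $\mu_j\ge-2$ and
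$$\Bigl|\sum_j\mu_j\Bigr|\le\gamma/2,\qquad\text{hence}\qquad|\mu_j|\le2n. \tag{4}$$
Among the $n+1$ numbers $-\delta/4-2i\gamma$ with $0\le i\le n$, choose one, $a=a(t)$, at distance at least $\gamma$ from every $\mu_j$. Put
$$W_t=\langle x_j:\mu_j<a\rangle .$$
This subspace is proper, by (4).

If $U\oplus\langle x_j:j\notin I\rangle=\overline{\mathbb Q}^n$, then (A) and (3) give
$$h_t(U)\ge t\sum_{j\in I}\mu_j-2n^2.$$
We use this twice.

First, if $x\notin W_t$, take $U=\langle x\rangle$ and $I=\{j\}$ for a suitable $j$ with $\mu_j>a$. Then $h_t(x)\ge-3\delta t/4-2n^2>\Delta/n-\delta t$. So **$W_t$ contains all solutions of (1).**

Second, if $U\ne W_t$, we can choose $I\ne\{j:\mu_j<a\}$. Comparing with the upper bound for $h_t(W_t)$ in (3) gives
$$\frac{h_t(U)}t-a\dim U\ \ge\ \frac{h_t(W_t)}t-a\dim W_t+\gamma-\frac{3n^2}t. \tag{5}$$

Call $t\geq t_*$ *tame* if $h(W_t)\le\eta t$, and *wild* otherwise.

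Suppose $t\le t'$ are tame, have the same $a$, and $W_t\ne W_{t'}$. Both subspaces have height at most $\eta t'$. Applying (5) and (2) at $t'$ gives
$$w(W_t)-a\dim W_t\ \ge\ w(W_{t'})-a\dim W_{t'}+\gamma/2 .$$
The values of $w-a\dim$ lie in $[-2n,2n]$. So tame parameters give at most $(n+1)(8n/\gamma+1)$ distinct subspaces $W_t$.

**Proposition 5.** *There are no wild $t_1,\dots,t_m$ with $t_{k+1}\ge2\Omega t_k$ for all $k$.*

Granting this, a greedy choice covers all wild parameters by fewer than $m$ intervals $[\tau,4\Omega\tau]$. These intervals and $[t_0,t_*]$ are covered by $\Lambda^C$ intervals to which the gap principle applies. Theorem 3 follows.

### 3.3. Proof of Proposition 5

Suppose such $t_k$ exist. Let $g_k$ be the matrix whose columns $x_{k1},\dots,x_{kn}$ form the basis chosen at $t_k$. Let $\mu_k=(\mu_{kj})_j$ and $a_k$ be the associated numbers. Put $r_k=\lfloor T/t_k\rfloor$, and let $T\to\infty$ with everything else fixed.

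**Step 1: many auxiliary polynomials.** Consider polynomials in $m$ blocks $X_1,\dots,X_m$ of $n$ variables, homogeneous of degree $r_k$ in $X_k$. They form a space of dimension $\mathcal N=e^{o(T)}$.

For an exponent $b=(b_{kj})$ put $\beta_k=(b_{kj}/r_k)_j$. If $b$ is uniformly random, the vectors $\beta_k$ are independent. The coordinates of each are exchangeable, with mean $1/n$. Call $b$ *typical* if
$$\Bigl|\sum_k\beta_{kj}-m/n\Bigr|\le\varepsilon m\quad\text{for all }j.$$
By Hoeffding's inequality, the proportion of atypical exponents is at most $2ne^{-2\varepsilon^2m}\le1/(4R^n)$.

For every basis $\ell_1,\dots,\ell_n$ contained in $\mathcal L$, require that $P$, written as a polynomial in the $\ell_i(X_k)$, involve only typical exponents. This imposes at most $\mathcal N/4$ linear conditions, each of height at most $Er_1$.

By (B), the solution space has a basis of average height at most $Er_1$. Keep the half of smallest height and rescale. We obtain a set $\mathcal P$ of at least $\mathcal N/4$ independent solutions, with coefficients in $\mathcal O_K$ whose conjugates are at most $e^{Er_1}$ in modulus.

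**Step 2: vanishing at $g$.** For variable $n\times n$ matrices $G_k$ write
$$P(G_1y_1,\dots,G_my_m)=\sum_bf_{P,b}(G)\,y^b .$$
Each $f_{P,b}$ is homogeneous of degree $r_k$ in $G_k$. For $P\in\mathcal P$, its coefficients lie in $\mathcal O_K$ and have conjugates at most $e^{Er_1}$. Put $\operatorname{wt}(b)=\sum_k\mu_k\cdot\beta_k$. We claim that
$$f_{P,b}(g)=0\quad\text{if }P\in\mathcal P\text{ and }\operatorname{wt}(b)<-n\varepsilon m-2. \tag{6}$$

Put $\xi_{kjv}=\max_i(\log|\ell_{iv}(x_{kj})|_v-t_kc_{iv})$, so that $\int\xi_{kjv}=t_k\mu_{kj}$. At a place $v$, expand $P$ in the forms $\ell_{iv}(X_k)$ and substitute $\ell_{iv}(g_ky_k)=\sum_j\ell_{iv}(x_{kj})y_{kj}$. This gives
$$\log|f_{P,b}(g)|_v\le\kappa_v+\sum_{k,j}b_{kj}\xi_{kjv}+\max_{b'\text{ typical}}\sum_{k,i}b'_{ki}t_kc_{iv}.$$
Here $\kappa_v$ accounts for the coefficients and the number of terms, and $\int\kappa_v\le Er_1\le T$.

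Since $r_kt_k=T(1+o(1))$ and $\sum_ic_{iv}=0$, the maximum is at most $(n\varepsilon m+o(1))T\max_i|c_{iv}|$. If $f_{P,b}(g)\ne0$, the product formula therefore yields
$$0\le1+\operatorname{wt}(b)+n\varepsilon m+o(1),$$
uniformly in $P$ and $b$. This proves (6).

**Step 3: a second basis in each block.** Substituting $G_k=g_k(I+U_k)$ gives
$$\sum_bf_{P,b}(G)y^b=\sum_{b'}f_{P,b'}(g)\,\bigl((I+U)y\bigr)^{b'} .$$
Consider a term of degree $e_k$ in each $U_k$ in the coefficient of $y^b$. It comes from exponents $b'$ obtained from $b$ by moving at most $e_k$ units within block $k$. By (4), these satisfy $\operatorname{wt}(b')\le\operatorname{wt}(b)+4n\sum e_k/r_k$.

Since $n\varepsilon m\ge4n+2$, it follows from (6) that every member of
$$\mathcal F=\{f_{P,b}:P\in\mathcal P,\ \operatorname{wt}(b)<-2n\varepsilon m\}$$
has all derivatives of weighted order at most $1$ vanishing at $g$.

By Lemma 4, $\mathcal F$ vanishes on a product $\prod Y_k\ni g$, where points of height at most $Et_k/t_1$ are dense in $Y_k$. Since $g_k$ is invertible, $Y_k$ contains an invertible matrix $g_k'$ of height at most $Et_k/t_1$.

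Let $W_k'$ be the span of the columns of $g_k'$ whose indices $j$ satisfy $\mu_{kj}<a_k$. As $t_1\ge t_*$,
$$h(W_k')\le nh(g_k')+\log n!\le\eta t_k .$$
But $t_k$ is wild, so $W_k'\ne W_{t_k}$.

Moreover, $\mathcal F$ vanishes at each of the $2^m$ tuples formed by choosing $g_k$ or $g'_k$ in every block. Thus, in the coordinates given by any such tuple of bases, every $P\in\mathcal P$ involves only monomials of weight at least $-2n\varepsilon m$.

**Step 4: too few such polynomials exist.** Give the $j$-th columns of $g_k$ and $g'_k$ the weight $\mu_{kj}$. Each matrix then defines an increasing filtration, whose step at level $s$ is spanned by the columns of weight at most $s$.

Any two filtrations have a common adapted basis. Choose one, and let $\alpha_k,\alpha_k'\in\mathbb R^n$ be the weights of its members for the two filtrations. Both vectors are permutations of $\mu_k$.

An old coordinate function of weight $s$ vanishes on all steps of its filtration below level $s$. It is therefore a combination of new coordinate functions of weight at least $s$. So the conclusion of Step 3 persists in the new coordinates, for each of the $2^m$ choices of weights. Hence every exponent $b$ occurring in some $P\in\mathcal P$ in the new coordinates satisfies
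$$\sum_k\min(\alpha_k\cdot\beta_k,\ \alpha_k'\cdot\beta_k)\ge-2n\varepsilon m. \tag{7}$$

We show that (7) is rare. Fix $k$ and put $\zeta=\alpha_k-\alpha'_k$. The subspaces $W_{t_k}$ and $W_k'$ are distinct and have equal dimension. So there are indices $i,j$ with $\zeta_i\ge2\gamma$ and $\zeta_j\le-2\gamma$.

Conditionally on $b_{ki}+b_{kj}=q$, the entry $b_{ki}$ is uniform on $\{0,\dots,q\}$, so $|b_{ki}-b_{kj}|$ has mean at least $q/2$. Therefore $\mathbb E|\beta_{ki}-\beta_{kj}|\ge1/n$. Swapping these two coordinates preserves the distribution, so
$$2\,\mathbb E|\zeta\cdot\beta_k|\ge(\zeta_i-\zeta_j)\,\mathbb E|\beta_{ki}-\beta_{kj}|\ge4\gamma/n .$$
By (4), the $k$-th summand in (7) has mean
$$\frac1n\sum_j\mu_{kj}-\frac12\mathbb E|\zeta\cdot\beta_k|\le-\frac\gamma{2n}=-4n\varepsilon .$$

The summands are independent and lie in $[-2n,2n]$. By Hoeffding's inequality, (7) holds for a proportion at most $e^{-\varepsilon^2m/2}<1/4$ of all exponents. This contradicts the independence of the at least $\mathcal N/4$ members of $\mathcal P$. Proposition 5 and Theorem 3 are proved. ∎

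## 4. Linear equations in multiplicative groups

For $x\in(\overline{\mathbb Q}^*)^N$ put
$$\|x\|=\int\bigl(\max_i\log|x_i|_v-\min_i\log|x_i|_v\bigr).$$
The product formula gives $h(x_i/x_j)\le h(x)\le\|x\|\le Nh(x)$.

The same expression defines a seminorm on the real span of the vectors $\log x=(\log|x_i|_v)_{i,v}$. For a group of rank $r$ this span has dimension at most $r$. So any subset of a ball of radius $\rho$ in it contains an $\epsilon$-net of size at most $(1+2\rho/\epsilon)^r$.

**Lemma 6 (large solutions).** *Let $N\ge2$ and let $\Gamma\subset(\overline{\mathbb Q}^*)^N$ have rank $r$. Consider the solutions of $x_1+\dots+x_N=0$ of the form $x=gz$, with*
$$g\in\Gamma,\qquad z\in(\overline{\mathbb Q}^*)^N,\qquad\|g\|\ge6N^3(1+h(z)).$$
*They lie in at most $N^{C(r+1)}$ proper subspaces of this hyperplane.*

*Proof.* Put $t=\|g\|$ and $n=N-1$. At the cost of a factor $(1+8N^2)^r$, we may assume that $t^{-1}\log g$ is within $1/(4N^2)$ of a fixed vector $w=\|g_0\|^{-1}\log g_0$, where $g_0\in\Gamma$.

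Identify the hyperplane with $\overline{\mathbb Q}^n$ using the first $n$ coordinates. At each $v$, discard an index $i$ maximising $w_{iv}$. Use the other $n$ coordinate forms, with weights $c_{iv}=w_{iv}-\bar w_v$, where $\bar w_v$ is the mean of the retained $w_{iv}$. Then $R=N$, $H=\Delta=0$, and $\int\max_i|c_{iv}|\le1$.

By the product formula,
$$\int\bar w_v=-\frac1n\int\max_iw_{iv}\le-\frac1{N^2}.$$
Hence
$$h_t(x)\le t\int\bar w_v+\|\log g-tw\|+h(z)\le-\frac t{2N^2}.$$
If $n=1$, this contradicts the product formula, so there are no such solutions. Otherwise apply Theorem 3 with $\delta=1/(2N^2)$, noting that $t\ge6N^3\ge t_0$. ∎

**Lemma 7 (small solutions).** *There is an absolute constant $C_0$ with the following property. Let $2\le s\le N$, and let $P_1,\dots,P_s\in\overline{\mathbb Q}[X]$ have degree less than $N$ and be not all zero. Let $n_1,\dots,n_J$ be distinct integers and $x_1,\dots,x_J\in(\overline{\mathbb Q}^*)^s$. Suppose that*

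* *$\sum_iP_i(n_j)x_{ji}=0$ for all $j$;*
* *$\|x_j/x_{j'}\|\le N^{-C_0}$ for all $j,j'$;*
* *for each $i\ne i'$, the $J$ ratios $x_{ji}/x_{ji'}$ are distinct.*

*Then $J\le N^{C_0}$.*

*Proof.* Put $\epsilon=N^{-C_0}$ and assume $J\ge N$. Replace $x_{ji}$ by $x_{ji}x_{11}/(x_{j1}x_{1i})$ and rescale the $P_i$ accordingly. Then $h(x_{ji})\le\epsilon$ for all $i,j$. Apply (F) to the vectors $(1,n_j,\dots,n_j^{N-1})$ to obtain unit vectors $\varphi_j$.

Let $\sigma$ be a uniformly random complex embedding of a number field containing all the data. The conjugated equations take the form
$$\sum_i(b_i\cdot\varphi_j)\,\sigma x_{ji}=0,$$
where the $b_i\in\mathbb C^N$ depend on $\sigma$ but not on $j$. Scale them so that $\max_i|b_i|=|b_{i_0}|=1$.

Put $\omega_{ji}=\sigma x_{ji}/|\sigma x_{ji}|$. Then
$$\Bigl|\sum_i(b_i\cdot\varphi_j)\omega_{ji}\Bigr|\le\min\Bigl(N,\sum_i\bigl||\sigma x_{ji}|-1\bigr|\Bigr)\le2N\sum_i\bigl|\log|\sigma x_{ji}|\bigr| .$$
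The right side has expectation at most $4N^2\epsilon$.

Multiply the sum on the left by the complex conjugate of $(b_{i_0}\cdot\varphi_j)\omega_{ji_0}$, and average over $j$. By (F), the term $i=i_0$ contributes $1/N$. Taking expectations gives
$$\frac1N\le\sum_{i\ne i'}\sum_{k,l}\mathbb E|G_{ii'kl}|+4N^2\epsilon,\qquad G_{ii'kl}=\frac1J\sum_j\varphi_{jk}\varphi_{jl}\,\omega_{ji}\overline{\omega_{ji'}} .$$
So $\mathbb E|G_{ii'kl}|\ge1/(2N^5)$ for some choice of indices. For this choice put $y_{jj'}=x_{ji}x_{j'i'}/(x_{ji'}x_{j'i})$. Expanding the second moment gives
$$\frac1{4N^{10}}\le\frac1{J^2}\sum_{j,j'}\Bigl|\mathbb E\frac{\sigma y_{jj'}}{|\sigma y_{jj'}|}\Bigr| .$$

We have $h(y_{jj'})\le\epsilon$. By (E), we can choose $D_0=N^C$, and then $C_0$ large, so that two things hold. Every term with $\deg y_{jj'}>D_0$ is at most $1/(8N^{10})$. Every $y_{jj'}$ of degree at most $D_0$ is a root of unity.

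There are at most $2D_0^3$ roots of unity of degree at most $D_0$. For fixed $j'$ the numbers $y_{jj'}$ are distinct. Therefore $1/(8N^{10})\le2D_0^3/J$, which proves the lemma. ∎

Call a subspace of $\overline{\mathbb Q}^N$ *binomial* if it is defined by equations $x_i=\theta x_j$ with $\theta\ne0$. The set of equations may be empty.

**Proposition 8.** *Let $N\ge2$, let $\Gamma\subset(\overline{\mathbb Q}^*)^N$ have rank $r$, and let $S\subset\Gamma$ be non-empty with linear span $L$. If $L$ is not binomial, then $S$ is covered by $N^{C(r+1)}$ proper subspaces of $L$. Consequently, $S$ is always covered by $N^{CN(r+1)}$ binomial subspaces of $L$.*

*Proof.* Keep one coordinate from each class of coordinates that are proportional on $L$. Since $L$ is not binomial, the remaining coordinates are linearly dependent on $L$.

Project to a minimal dependent subset and rescale the coordinates. The image of $L$ is then the whole hyperplane $\sum x_i=0$, and no two coordinates are proportional on it. The image of $S$ lies in a group of rank at most $r+1$. It suffices to cover this image by proper subspaces of the hyperplane.

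Lemma 6, with $z=1$, handles the points with $\|x\|\ge6N^3$. The other points split into $N^{C(r+1)}$ sets of diameter at most $N^{-C_0}$.

In each such set choose a maximal subset on which all ratios $x_i/x_j$ with $i\ne j$ are injective. By Lemma 7 with constant polynomials, it has at most $N^{C_0}$ elements. By maximality, every point of the set shares some ratio with one of them. So the set is covered by $N^{C_0+2}$ proper subspaces of the form $x_i=\theta x_j$.

The last assertion follows by iterating at most $N$ times, since the span of a single point is binomial. ∎

**Proof of Theorem 2.** Take any finite set of solutions without vanishing subsums. Consider the $\mathbb Q$-algebra generated by their coordinates and the $a_i$. Invert these generators, all the subsums, and all non-zero differences of coordinates. A homomorphism from this algebra to $\overline{\mathbb Q}$ keeps the solutions distinct and their subsums non-zero, and does not increase the rank. So we may assume $F=\overline{\mathbb Q}$.

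By Proposition 8, the points $(x,1)$ lie in $n^{Cn(r+1)}$ binomial subspaces of the hyperplane $\sum a_ix_i=x_{n+1}$. On such a subspace, the terms in each class of proportional coordinates sum to zero. If it contains a solution without vanishing subsums, there can be only one class. It is then a line and contains just one solution. ∎

We also need a version for subvarieties of tori. It is singly exponential in the dimension, whereas the bound of Rémond [R] is doubly exponential.

**Corollary 9.** *Let $X\subset\mathbb G_m^k$ be defined over $\overline{\mathbb Q}$ by polynomials of degree at most $D$ that involve at most $N$ monomials in all, where $N\ge2$. If $\Gamma\subset\mathbb G_m^k(\overline{\mathbb Q})$ has rank $r$, then $X\cap\Gamma$ is covered by at most $(DN^{C(r+1)})^k$ cosets of algebraic subgroups, each coset contained in $X$.*

*Proof.* Let $\phi$ be the vector of monomials and put $A=N^{C(r+1)}$. We show by induction on $\dim Y$ that, for irreducible $Y$, the set $S=X\cap\Gamma\cap Y$ is covered by $\deg Y\,(DA)^{\dim Y}$ such cosets. We may assume $S$ is non-empty.

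If the span $L$ of $\phi(S)$ is binomial, then $\phi^{-1}(L)$ is a single coset contained in $X$. This includes the case $\dim Y=0$.

Otherwise, Proposition 8 covers $S$ by $A$ hypersurfaces of degree at most $D$, none containing $Y$. Each cuts $Y$ in components of smaller dimension and of total degree at most $D\deg Y$. Apply the induction hypothesis to these components. Finally take $Y=\mathbb G_m^k$. ∎

## 5. Proof of Theorem 1

**Reduction to $\overline{\mathbb Q}$.** Consider the $\overline{\mathbb Q}$-algebra generated by the roots, the coefficients of the $P_i$, and the inverses of the roots and leading coefficients. It is the coordinate ring of an irreducible variety. Each non-constant ratio $\lambda_i/\lambda_j$ has modulus different from $1$ on a dense open set of complex points.

Algebraic points are dense in the complex topology, so we may specialise at one lying in all these open sets. This preserves the order, non-degeneracy, all algebraic roots, and all zeros.

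**Proof of (a).** The vectors $(\lambda_1^n,\dots,\lambda_d^n)$ with $u_n=0$ lie in a hyperplane. By Proposition 8 they lie in $d^{Cd}$ proper binomial subspaces. On each of these some ratio $(\lambda_i/\lambda_j)^n$ is constant, and this determines $n$. ∎

For a simple algebraic LRS, the same argument in the division group gives at most $d^{Cd}$ rational zeros in the sense of [BOPW].

### 5.1. Roots separated in height

**Proposition 10.** *Write a non-degenerate algebraic LRS of order $d$ as $u=u'+u''$, by splitting its roots into two non-empty sets. Let $0<\eta\le1/2$. Suppose $h(\lambda'/\lambda'')\ge\eta$ for all roots $\lambda'$ of $u'$ and $\lambda''$ of $u''$. Then at most $d^{Cd}\log(1/\eta)$ integers $n$ satisfy $u_n=0\ne u'_n$.*

*Proof.* Let $\mathcal U$ be the translation-invariant space spanned by the $d$ sequences $n^k\lambda_i^n$ with $k\le\deg P_i$. For a finite non-empty set $Z$ of the integers in question, let $\rho(Z)$ be the dimension of the restriction of $\mathcal U$ to $Z$. Since $1\le\rho(Z)\le d$, it suffices to prove the following and iterate.

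*Claim. Either $|Z|\le d^C\log(1/\eta)$, or some $Z'\subset Z$ has $|Z'|\ge d^{-C}|Z|$ and $\rho(Z')<\rho(Z)$.*

Assume $|Z|\ge4$. Translate so that at least a quarter of $Z$ is positive and at least a quarter is negative.

The linear relations on $Z$ among the sequences $n^k\lambda_i^n$ are spanned by those of minimal support. Now $u$ is a relation and $u'$ is not. So some relation of minimal support,
$$\sum_{j=1}^Na_jn^{k_j}\theta_j^n=0\qquad(n\in Z),$$
involves roots from both sets. Thus $2\le N\le d$ and $\|\theta\|\ge\eta$. By minimality, the vectors $x(n)=(a_jn^{k_j}\theta_j^n)_j$ with $n\in Z$ span the hyperplane $\sum x_j=0$.

Write $x(n)=g(n)z(n)$ with $g(n)=(a_j\theta_j^n)_j$. The $g(n)$ lie in a group of rank at most $2$, and $h(z(n))\le d\log|n|$ for $n\ne0$. Call $n$ *large* if $n\ne0$ and
$$\|g(n)\|\ge6d^3(1+d\log|n|).$$
If at least a quarter of $Z$ is large, Lemma 6 gives a subset of size at least $d^{-C}|Z|$ that satisfies a new relation. This is the second alternative.

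Otherwise $Z$ has non-large elements of both signs. Let $n_-<0<n_+$ be the extreme ones, and put $M=n_+-n_-$. The interval $[n_-,n_+]$ contains at least three quarters of $Z$, and
$$M\|\theta\|\le\|g(n_+)\|+\|g(n_-)\|\le d^C\log M .$$
Since $\|\theta\|\ge\eta$, we get $\log M\le C\log(d/\eta)$, and hence $M\|\theta\|\le d^C\log(1/\eta)$.

Cut $[n_-,n_+]$ into $d^C\log(1/\eta)$ intervals of length at most $d^{-C_0}/\|\theta\|$. In the relation, collect the terms with equal $\theta_j$. By non-degeneracy, Lemma 7 applies, and each interval contains at most $d^{C_0}$ elements of $Z$. This is the first alternative. ∎

**Proof of (b).** If there is only one root, there are fewer than $d$ zeros. Otherwise take $u'_n=P_1(n)\lambda_1^n$, which has fewer than $d$ zeros. Ratios of roots have degree at most $D^2$, so by (E) Proposition 10 applies with $\eta=c/D^4$. For rational sequences we have $D\le d$. ∎

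### 5.2. Removing the dependence on the degree

**Proposition 11.** *Let $Z$ be a finite set of zeros of a non-degenerate algebraic LRS of order at most $d$. Either $|Z|\le e^{Cd^2}$, or there are a progression $n_0+q\mathbb Z$ and roots $\lambda_i,\lambda_j$ with*
$$|Z\cap(n_0+q\mathbb Z)|\ge e^{-Cd^2}|Z|,\qquad q\,h(\lambda_i/\lambda_j)\ge\exp(-e^{Cd^2}).$$

*Proof.* Dividing by the greatest common divisor of the $P_i$ loses fewer than $d$ zeros, so assume they have no common root. By (a), we may also assume $\kappa=\max\deg P_i\ge1$. Note that $s+\kappa\le d$.

Let $K/\mathbb Q$ be a finite Galois extension containing all the data. For $\sigma\in\operatorname{Gal}(K/\mathbb Q)$ put
$$R_\sigma(y,y')=\operatorname{Res}_X\Bigl(\sum_iP_i(X)y_i,\ \sum_iP_i^\sigma(X)y_i'\Bigr).$$
This polynomial has bidegree $(\kappa,\kappa)$, so it involves at most $4^d$ monomials $y^wy'^{w'}$. For $n\in Z$ we have $R_\sigma(\lambda^n,\sigma\lambda^n)=0$, because $X=n$ is a common root.

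By Corollary 9, these points lie in at most $A=e^{Cd^2}$ cosets on which $R_\sigma$ vanishes. We may assume $|Z|\ge2A$. By Cauchy–Schwarz, at least $|Z|^2/(2A)$ ordered pairs $n_0\ne n$ in $Z$ then give points in a common coset.

Let $\mathcal Q$ be the set of quotients of two monomials of degree $\kappa$ in $\lambda$. It has at most $4^d$ elements.

*Claim. For each such pair, with $e=n-n_0$, there are $\alpha,\beta\in\mathcal Q$, with $\alpha$ not a root of unity, such that $\sigma(\alpha^e)=\beta^e$.*

Since the two points lie in a common coset, $R_\sigma(\lambda^{n_0+ej},\sigma\lambda^{n_0+ej})=0$ for all $j\in\mathbb Z$. Group the monomials of $R_\sigma$ by the value of $(\lambda^w\sigma\lambda^{w'})^e$. By Vandermonde's determinant, the terms in each group sum to zero at $(\lambda^{n_0},\sigma\lambda^{n_0})$.

Suppose the claim fails. Then within each group both $\lambda^w$ and $\sigma\lambda^{w'}$ are constant up to roots of unity. Let $Q$ be the number of roots of unity in $K$. It follows that
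$$R_\sigma(\lambda^{n_0+Qa},\sigma\lambda^{n_0+Qb})=0\qquad\text{for all }a,b\in\mathbb Z .$$
Choose $a$ so that $\sum_iP_i(X)\lambda_i^{n_0+Qa}$ has degree exactly $\kappa$. For each of its roots $\xi$, the sequence $b\mapsto\sum_iP_i^\sigma(\xi)\,\sigma\lambda_i^{n_0+Qb}$ is simple and non-degenerate. It is non-zero because the $P_i^\sigma$ have no common root. So some $b$ avoids the finitely many zeros of these sequences, and for this $b$ the resultant is non-zero. This contradiction proves the claim.

Now average over $\sigma$, and put $D=\lceil4A\cdot16^d\rceil$. There are fixed $n_0,\alpha,\beta$ such that $n\ne n_0$ and $\sigma(\alpha^{n-n_0})=\beta^{n-n_0}$ hold for a proportion at least $2/D$ of all pairs $(\sigma,n)$.

Hence, for at least $|Z|/D$ elements $n\ne n_0$, this equality holds for a proportion at least $1/D$ of all $\sigma$. For these $n$, the number $\alpha^{n-n_0}$ has degree at most $D$. Let $\mathcal E$ be the set of the differences $n-n_0$ so obtained, and let $q=\gcd\mathcal E$.

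Let $e^*$ be a non-zero common multiple of $\mathcal E$, and put $K_0=\mathbb Q(\alpha^{e^*})$. For $e\in\mathcal E$, the field $\mathbb Q(\alpha^e)$ contains $K_0$, with relative degree $f\le D$. In particular $[K_0:\mathbb Q]\le D$. The conjugates of $\alpha^e$ over $K_0$ differ from it by roots of unity. Taking the norm shows that $\alpha^{ef}$ lies in $K_0$ up to a root of unity.

The integers $j$ for which $\alpha^j$ has this property form a group, which therefore contains $D!\,q$. By (E),
$$D!\,q\,h(\alpha)\ge c/D^2 .$$
Finally, $\alpha$ is a product of $\kappa$ ratios of roots, and $D\le e^{Cd^2}$. This gives the required bound. ∎

**Proof of (c).** Let $\nu(d)$ be the supremum of the number of zeros of non-degenerate algebraic LRS of order at most $d$. Then $\nu(1)=0$.

Take a finite set of more than $e^{Cd^2}$ zeros. By Proposition 11, at the cost of a factor $e^{Cd^2}$, we may pass to a subsequence $u_{n_0+qn}$ in which some ratio of roots has height at least $\eta_0=\exp(-e^{Cd^2})$.

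Join two roots of this subsequence when their ratio has height less than $\eta_0/d$. By the triangle inequality the resulting graph is disconnected. Split the subsequence accordingly as $u'+u''$, with $u'$ of order at most $d/2$.

The sequence $u'$ has at most $\nu(\lfloor d/2\rfloor)$ zeros. By Proposition 10 there are at most $d^{Cd}\log(d/\eta_0)\le e^{Cd^2}$ other zeros. Thus
$$\nu(d)+1\le e^{Cd^2}\bigl(\nu(\lfloor d/2\rfloor)+1\bigr).$$
Iterating and summing the geometric series in the exponent gives $\nu(d)\le e^{Cd^2}$. ∎
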